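# Y-systems with zero entropy and q-Painlevé equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the degree growth of every Y-system that comes from a regular period of a quiver. The algebraic entropy is read off from the positive zeros of two determinants. When it vanishes, the degrees are bounded, linear or cubic. In the cubic case the Y-system is always of q-Painlevé type, whatever its order: two Casimirs evolve by $t\mapsto qt$, the degrees on a generic symplectic leaf grow quadratically, and there is a space of initial conditions in the sense of Sakai. The main tool is a finiteness theorem for stable modules over Jacobian algebras, which may be infinite-dimensional.

## 1. Introduction

A quiver that returns to itself after a sequence of mutations defines two recurrences: a T-system for cluster variables and a Y-system for coefficients [FZ, FM, Nak]. Three kinds of integrable behaviour have been seen in them. Some are periodic [Ke, IIKKN], and some are linearizable [FM, FH]. Hone and Inoue [HI] and Okubo [O] found that others are q-Painlevé equations, or higher-order analogues of these. Hone and Inoue also pointed out that most Y-systems should have positive algebraic entropy [BV], and asked how their construction relates to Sakai's geometric theory [S].

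It is natural to ask which Y-systems have zero entropy, and whether a fourth kind of behaviour can occur. Partial answers are known.

- Fordy and Hone [FH] conjectured an entropy formula for period 1 quivers, and derived a classification from it.
- Galashin and Pylyavskyy [GP] found a necessary condition for zero entropy of bipartite T-systems, and conjectured the converse.
- Ishibashi and Kano [IK] studied entropy under a hypothesis of sign stability.
- Mizuno [M1] encoded Y-systems by pairs of polynomial matrices, and gave a necessary condition for periodicity.

On the geometric side, the second-order q-Painlevé equations have been realized on cluster varieties [BGM, M2]. In higher dimensions, spaces of initial conditions have been worked out in examples [CT, STC].

Here we treat all Y-systems of regular periods of quivers, that is, the skew-symmetric case of the general Y-systems in section 4 of [HI]. They can be written as

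$$Y_a(n)\,Y_a(n-p_a)=\prod_{c=1}^r\prod_{0<p<p_a}\frac{(1+Y_c(n-p))^{N^-_{ac;p}}}{(1+Y_c(n-p)^{-1})^{N^+_{ac;p}}},\qquad a\in[1,r]. \tag{1.1}$$

Following [M1], put

$$A_\pm(z)=\operatorname{diag}(1+z^{p_a})-N_\pm(z),\qquad N_\pm(z)_{ac}=\sum_pN^\pm_{ac;p}z^p .$$

Let $\lambda$ be the largest of the numbers $z$ and $1/z$, where $z$ runs over the positive zeros of $\det A_+\det A_-$. Put $\lambda=1$ if there are no such zeros. Let $\varphi$ be the map that advances time by one step, and $d_n$ the degree of $\varphi^n$. We assume that (1.1) is *indecomposable*, meaning that it does not split into two independent sets of equations.

**Theorem 1.1.** *The algebraic entropy of (1.1) is $\log\lambda$. If $\lambda=1$, then:*

1. *if neither $\det A_+(1)$ nor $\det A_-(1)$ vanishes, the Y-system is periodic;*
2. *if exactly one of them vanishes, $d_n\asymp n$;*
3. *if both vanish, $d_n\asymp n^3$.*

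Let $B$ be the exchange matrix. The monomials $y^\gamma$ with $B\gamma=0$ are Casimirs of the cluster Poisson bracket. Their level sets are the symplectic leaves, of dimension $\operatorname{rank}B$.

**Theorem 1.2.** *In case 3 of Theorem 1.1 the following hold.*

(a) *There are monomial Casimirs $q\ne1$ and $t$ with $\varphi^*q=q$ and $\varphi^*t=qt$. For some $h$, the iterates $Z_n$ of every monomial Casimir satisfy $Z_{n+2h}Z_n=Z_{n+h}^2$.*

(b) *The degrees of $\varphi^n$ on the generic leaf are $\asymp n^2$. So are the degrees of the coefficient-free T-system.*

(c) *The generic leaf has a normal projective model $X$, with a reduced anticanonical divisor $D$, such that $\varphi$ is an isomorphism of $X$ in codimension one and preserves $D$. Here $X$ is defined over the algebraic closure of the field of Casimirs, on which $\varphi$ also acts.*

Thus the observation of [HI] has a converse: every such Y-system with zero entropy and faster than linear growth is a q-Painlevé system, in the sense of (a)–(c).

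The main difficulty is to show that the Perron eigenvalues of $A_\pm(z)$ cannot vanish to order greater than two at $z=1$. This is elementary for period 1 quivers and for bipartite quivers. In general we deduce it from the representation theory of quivers with potential.

### 1.1. Outline of the paper

Section 2 illustrates the results for Somos-4. Section 3 gives the entropy formula and the periodic case. Section 4 completes the proof of Theorem 1.1, and section 5 proves Theorem 1.2. Examples follow in section 6 and open questions in section 7. The finiteness theorem, Proposition 4.4, is proved in an appendix.

## 2. Motivating example: Somos-4

The Somos-4 Y-system is

$$Y_{n+4}Y_n=\frac{(1+Y_{n+3})(1+Y_{n+1})}{(1+Y_{n+2}^{-1})^2}.$$

It has $A_+=(1-z^2)^2$ and $A_-=(1-z)(1-z^3)$, so it belongs to case 3. By (3.5) below, the degrees of its F-polynomials have the generating function

$$\frac{z^4(1+z+z^2+z^3)}{A_+(z)A_-(z)} .$$

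The two double zeros at $z=1$ give a pole of order four, and $\deg Y_n\sim n^3/9$.

As shown in [HI], the quantity $Z_n=Y_{n+2}Y_{n+1}^2Y_n/(1+Y_{n+1})$ equals $tq^n$, and this is the q-Painlevé I equation. On the leaves, its tropical version is

$$\zeta_{n+2}+2\zeta_{n+1}+\zeta_n=\min(0,\zeta_{n+1}).$$

The solutions are periodic; for instance, $1,0,-1,1,-1,0,1,-2$ repeats. Thus the boundary divisors of the leaf have finite orbits, which makes a space of initial conditions possible. We shall see that the double zeros and the finite orbits are both general features.

## 3. Tropical solutions and entropy

### 3.1. Regular periods

A $\nu$-period of a quiver is regular if it contains exactly one mutation in each $\nu$-orbit of vertices [Nak]. If it consists of several rounds of simultaneous mutations, replace the quiver by the disjoint union of the quivers met along the way. This interlaces finitely many copies of the system, and does not change growth rates. We work throughout with the resulting normal form [M1].

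The quiver $Q$ has vertex set $I=\{(a,p):a\in[1,r],\ 0\le p<p_a\}$, and we call $a$ the *type* of $(a,p)$. The vertices $(c,0)$ are pairwise non-adjacent. Mutating all of them, and relabelling $(a,p)$ as $(a,p-1\bmod p_a)$, gives $Q$ again. This is the map $\varphi$.

Write $u^\pm=\max(\pm u,0)$ and $N^\pm_{ac;p}=(b_{(c,0),(a,p)})^\pm$. Let $Y_a(n)$ and $x_a(n)$ be the coefficient and the cluster variable at $(a,0)$ at time $n$. Then (1.1) holds, and the T-system is

$$x_c(n)\,x_c(n+p_c)=\prod_{a,p}x_a(n+p)^{N^+_{ac;p}}+\prod_{a,p}x_a(n+p)^{N^-_{ac;p}} .$$

With $A^\dagger(z)=A(1/z)^T$, the periodicity of $Q$ gives Mizuno's identity [M1]

$$A_+A_-^\dagger=A_-A_+^\dagger . \tag{3.1}$$

Reversing all arrows exchanges $A_+$ and $A_-$ and inverts the $Y_a(n)$. So all arguments are symmetric in the two signs.

**Lemma 3.1.** *Let $K\subset[1,r]$, and suppose that $(N_\pm)_{ac}=0$ whenever $c\in K$ and $a\notin K$. Then $K$ is empty or equals $[1,r]$.*

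*Proof.* Mutations of types in $K$ change no arrow at a vertex whose type is outside $K$. A vertex of type in $K$ has no neighbours of type outside $K$ when it is mutated. Mutations at such non-neighbours do not change its arrows, so it never acquires any. Now use indecomposability. ∎

### 3.2. Tropical solutions and degrees

Orders of vanishing of the coefficients mutate by

$$\zeta_k\mapsto-\zeta_k,\qquad \zeta_i\mapsto\zeta_i+(b_{ki})^+\zeta_k^+-(b_{ki})^-\zeta_k^-\quad(i\neq k). \tag{3.2}$$

A *tropical solution* is an orbit $\zeta(n)\in\mathbb R^I$ of the corresponding piecewise linear version of $\varphi$. Its *step values* $\zeta_a(n)=\zeta_{(a,0)}(n)$ satisfy

$$A_+\zeta^+=A_-\zeta^-, \tag{3.3}$$

where $z$ acts as the delay $n\mapsto n-1$. Conversely, a solution of (3.3) determines the orbit, by

$$\zeta_{(a,p)}(n)=-\zeta_a(n+p-p_a)+\sum_{c,\ j>p}\big(N^+_{ac;j}\zeta_c^+-N^-_{ac;j}\zeta_c^-\big)(n+p-j). \tag{3.4}$$

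For a sequence $u$ we write $u(z)=\sum_{n\ge0}u(n)z^n$.

Let $\eta$ and $\xi$ be the tropical solutions starting from $(1,\dots,1)$ and $-(1,\dots,1)$. Let $C(n)$ be the matrix whose columns are the c-vectors at time $n$. By sign coherence [DWZ2], $\eta_a(n)$ records the sign and the size of the c-vector at the mutated vertex. If the step values of $\zeta$ have weakly the same signs as those of $\eta$ before time $n$, then $\zeta(n)=C(n)^T\zeta(0)$. The g-vectors are the columns of $(C(n)^T)^{-1}$ [NZ].

Let $F_a(n)$ be the F-polynomial of $x_a(n)$, and $f_a(n)$ its total degree. Each F-polynomial has positive coefficients [LS], constant term 1, and a monomial divisible by all the others [DWZ2]. Those of non-initial variables are irreducible and distinct [CKQ].

By [FZ], $Y_a(n)$ is a quotient of two products of monomials and F-polynomials, whose sum is $F_a(n)F_a(n+p_a)$. These products are coprime, so

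$$\deg Y_a(n)=f_a(n)+f_a(n+p_a).$$

Set all the initial coefficients equal to a single variable. The degree of the numerator then exceeds that of the denominator by $-\xi_a(n)$. This gives

$$A_+^\dagger f=\eta^-+\xi^-,\qquad A_-^\dagger f=\eta^++\xi^+ . \tag{3.5}$$

We have $d_n\asymp\sum_a\sum_{0\le p<2p_a}f_a(n+p)$. Also $d_{n+1}\asymp d_n$, as for any birational map. It therefore suffices to prove lower bounds along one arithmetic progression.

We often use the following standard fact. If a rational power series has integer coefficients and radius of convergence at least 1, its coefficients are eventually quasi-polynomial. If they are also non-negative, a pole of largest order is at $z=1$.

### 3.3. Modules

Choose a nondegenerate potential on $Q$ over $\mathbb C$ [DWZ1]. Let $\Lambda$ be the completed Jacobian algebra, with conventions such that $\dim\operatorname{Ext}^1(S_k,S_i)=(b_{ki})^+$ for the simple modules. Let $\mathfrak m$ be the arrow ideal and $\Lambda_k=\Lambda/\mathfrak m^k$. A *module* is a finite-dimensional module over some $\Lambda_k$.

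A *presentation* over $\Lambda_k$ is a map $\sigma:P_1\to P_0$ of finitely generated projectives. Its *weight* is $[P_0]-[P_1]\in\mathbb Z^I$. Let $e_k(\theta,\theta')$ be the least value of $\dim\operatorname{Hom}(\sigma,\sigma'[1])$ in the homotopy category, for presentations of weights $\theta$ and $\theta'$. It is attained generically [DF], and it is subadditive in each argument. Note that $e_1(\theta,\theta')=\sum_i\theta_i^-\theta_i'^+$.

Weights pair with dimension vectors. Let $\overline{\mathcal T}_\theta$ be the class of modules all of whose quotients have $\theta\ge0$. A module $M$ in this class is *$\theta$-semistable* if $\theta(M)=0$. It is *stable* if, in addition, it is non-zero and its non-zero proper quotients have $\theta>0$.

We use three known facts.

**(M1)** [DWZ2] Each cluster variable $x$ has a presentation $\sigma_x$, whose weight $\theta_x$ is minus its g-vector. Under a change of initial seed, weights of cluster monomials transform by (3.2). For large $k$, the number
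$$E(x,x')=\dim\operatorname{Hom}(\sigma_x,\sigma_{x'}[1])+\dim\operatorname{Hom}(\sigma_{x'},\sigma_x[1])$$
does not depend on the initial seed. If $x$ is the $i$th initial variable, it is the degree in $y_i$ of the F-polynomial of $x'$.

**(M2)** [Nag] A mutation sequence determines a sequence of torsion classes $\mathcal T$ of modules, starting from 0. At a mutation with positive c-vector $\mathbf c$, the class $\mathcal T$ is replaced by the extension closure of $\mathcal T$ and one module of dimension vector $\mathbf c$. If $\mathbf c$ is negative, then $\mathcal T$ contains a module of dimension vector $-\mathbf c$, and is replaced by a smaller class.

**(M3)** [KY] The module category of the quiver with potential mutated at $k$ is equivalent to each of the two tilts at $S_k$.

By (M1) and the periodicity of $Q$, there are constants $K_l$ such that, for every $k$,

$$e_k(\theta_x,\theta_{x'})\le K_l\quad\text{if $x,x'$ belong to clusters at most $l$ time steps apart.} \tag{3.6}$$

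**Lemma 3.2.** *Let $\zeta=\eta$ or $\xi$. If $\zeta_a(n)$ and $\zeta_a(n+l)$ have opposite signs, both are bounded by a constant depending only on $l$. Moreover, the coefficients of $A_+(z)\zeta^+(z)$ and of $A_-(z)\zeta^-(z)$ are bounded above.*

*Proof.* By (M1) and periodicity, $\xi(n)$ is the weight of the product of the cluster variables at time $-n$. The first claim for $\xi$ is therefore (3.6) with $k=1$. For $\eta$, reverse the arrows.

If $\zeta_a(n)$ and $\zeta_a(n-p_a)$ are both positive, (3.3) gives $(A_+\zeta^+)_a(n)=-(N_-\zeta^-)_a(n)\le0$. Otherwise $\zeta_a^+(n)+\zeta_a^+(n-p_a)$ is bounded, by the first claim. The other sign is the same. ∎

### 3.4. Entropy and periodicity

By an *M-matrix* we mean a real square matrix $A$ with non-positive off-diagonal entries such that $vA>0$ for some row vector $v>0$. Such a matrix is invertible with $A^{-1}\ge0$. Its transpose and its principal submatrices are also M-matrices.

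We have $A_\pm(0)=1$, and $\operatorname{diag}(z^{-p_a})A_\pm(z)\to1$ as $z\to\infty$. By Perron–Frobenius theory, $A_\pm(z)$ is an M-matrix below the smallest positive zero of its determinant, and above the largest. At each of these two zeros it has a non-negative null vector.

**Lemma 3.3.** *Let $A(z)$ be a matrix of Laurent polynomials. Suppose that $Au\le s$ coefficientwise, where $u,s\ge0$ are power series and $u$ has positive radius of convergence.*

1. *If $A(z)$ is an M-matrix and $s(z)$ converges for $0<z<z_0$, then $u(z)$ converges there.*
2. *If $A(1)$ is an M-matrix, $s$ has bounded coefficients, and $u(z)$ converges for $z<1$, then $u$ has bounded coefficients.*

*Proof.* Suppose that $vA(R)>0$ with $v>0$. Let $\omega_n>0$ be weights with all ratios $\omega_{n+1}/\omega_n$ close enough to $R$, and with $\sum\omega_n|u(n)|<\infty$. Multiplying the inequality by $\omega_nv$ and summing gives
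$$\sum\omega_n|u(n)|\le K\sum\omega_n|s(n)|,$$
with $K$ independent of the weights.

For 1, suppose that the radius of convergence $R$ is less than $z_0$. Take $\omega_0=1$, with ratios $R+\epsilon$ for $n<n_0$ and $R-\epsilon$ afterwards. Letting $n_0\to\infty$ shows that $u(R+\epsilon)$ converges, a contradiction. For 2, take $\omega_n=(1-\epsilon)^{|n-n_0|}$. ∎

**Proposition 3.4.** *The entropy is $\log\lambda$. If $\det A_+\det A_-$ has no positive zero, the Y-system is periodic. Neither statement requires indecomposability.*

*Proof.* By Lemmas 3.2 and 3.3, the series $\eta^\pm$ and $\xi^\pm$ converge for $z<1/\lambda$. By (3.5), so does $f$. Hence the entropy is at most $\log\lambda$.

Let $z_0$ be the smallest or the largest positive zero. Then $A_\pm(z_0)w=0$ for one of the signs and some $w\ge0$, $w\ne0$. So $\zeta_a(n)=\pm w_az_0^{-n}$ solves (3.3). Since $|\zeta_a(n)|\lesssim\deg Y_a(n)$, we get $d_n\gtrsim z_0^{-n}$ for all $n\in\mathbb Z$.

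By (M1), the sum of the $f$'s over the cluster at time $n$ is the sum of $E(x,x')$ over the clusters at times $0$ and $n$. This is even in $n$, so $d_{-n}\asymp d_n$. The entropy formula follows.

If there is no positive zero, Lemma 3.3 shows that $\eta$, and hence $C(n)$, is bounded. The rows of $C(n)$ are integer orbits of a bijection, so $C(h)=1$ for some $h>0$. This implies that the Y-system has period $h$ [IIKKN, Theorem 5.1]. ∎

## 4. Y-systems with zero entropy

From now on $\lambda=1$. Thus $A_\pm(z)$ is an M-matrix for every positive $z\ne1$.

### 4.1. Recurrent classes

By (3.1), we may define

$$\Xi=(A_-^\dagger)^{-1}A_+^{-1}=(A_+^\dagger)^{-1}A_-^{-1},$$

and this matrix is non-negative for positive $z\neq1$.

**Lemma 4.1.** *Let $\delta$ be the leading coefficient of the row vector $(1,\dots,1)\,\Xi(z)$ as $z\to1^-$. Then $\delta>0$ and $\delta A_\pm(1)\ge0$.*

*Proof.* We have $\Xi A_\pm=(A_\mp^\dagger)^{-1}\ge0$, which gives the last inequalities. If $\delta_c=0$, they force $(N_\pm)_{ac}=0$ whenever $\delta_a>0$. Apply Lemma 3.1. ∎

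For each sign, the numbers $\delta_aN_\pm(1)_{ac}/(2\delta_c)$ are therefore the probabilities of moving from $c$ to $a$ in a substochastic Markov chain. Let $S_\pm$ be the union of its recurrent classes, and $J_\pm$ the complement. In particular, $(N_\pm)_{ac}=0$ if $c$ lies in a recurrent class of that sign and $a$ lies outside that class. Perron–Frobenius theory gives the following facts, for either sign.

- A principal submatrix of $A(1)$ is an M-matrix if and only if its index set contains no recurrent class. In particular, $\det A(1)=0$ if and only if $S\neq\emptyset$.
- The right kernel of $A(1)$ has a basis of integer vectors $w^\alpha$, each positive on one class $\alpha$ and zero elsewhere. The left kernel has a basis $v^\alpha$, where $v^\alpha_a/\delta_a$ is the probability of reaching $\alpha$ from $a$.
- For $z\ne1$, the entry $(A^{-1})_{ca}$ is positive if and only if $c=a$ or the chain can reach $c$ from $a$. The rows of $A^{-1}$ indexed by $J$ are regular at $z=1$.
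- The Perron eigenvalue of the block $A^\alpha(z)$ is positive on both sides of $z=1$, so it vanishes there to an even order $m_\alpha\ge2$. The rows of $A^{-1}$ indexed by $\alpha$ have poles of order at most $m_\alpha$. For $a,c\in\alpha$, the coefficient of $(1-z)^{-m_\alpha}$ in $(A^{-1})_{ca}$ is a fixed positive multiple of $w^\alpha_cv^\alpha_a$.

By (3.1), if $vA_+(1)=0$ then

$$(vA_-(1))^T\in\ker A_+(1). \tag{4.1}$$

**Lemma 4.2.** *If $S_+$ and $S_-$ are non-empty, every recurrent class of either sign meets one of the other sign.*

*Proof.* Let $v=\sum_\alpha v^\alpha$, summed over the classes of sign $+$. By (4.1), both $vA_\pm(1)$ vanish on $J_+$. Lemma 3.1, applied to the zero set of $v$, gives $v>0$. So the $+$ chain can reach $S_+$ from every type.

Take $a$ in a class $\beta$ of sign $-$, and take $a'$ in a class $\alpha$ of sign $+$ that can be reached from $a$. The second expression for $\Xi$ gives $\Xi_{aa'}>0$. By the first expression, some $c$ has $(A_-^{-1})_{ca}\ne0$ and $(A_+^{-1})_{ca'}\neq0$. Thus $c\in\alpha\cap\beta$. ∎

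In the rest of this section we assume $S_+\ne\emptyset$, and write $S,J$ for $S_+,J_+$. We also use $J$ for the set of vertices with types in $J$.

**Lemma 4.3.** *The full subquiver $Q_J$ defines a periodic Y-system, of some period $h$. As long as the step values of a tropical solution are non-negative on $S$, its $J$-components form a tropical solution for $Q_J$.*

*Proof.* When a vertex of type in $S$ is mutated, all its arrows to or from $J$ have the same direction. So the mutation does not change $Q_J$. If the step value is non-negative, it does not change the $J$-components either.

The matrices of $Q_J$ are the principal submatrices $A_\pm^J$. By Lemma 4.2, $J$ contains no recurrent class of either sign. Now apply Proposition 3.4. ∎

### 4.2. Linear growth of c-vectors

By subadditivity, the limit

$$\bar e_k(\theta,\theta')=\lim_{L,L'\to\infty}\frac{e_k(L\theta,L'\theta')}{LL'}\le e_k(\theta,\theta')$$

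exists. It is sublinear in each argument and is $O(|\theta||\theta'|)$, so it extends continuously to real weights. The following result is proved in the appendix.

**Proposition 4.4.** *Let $w\in\mathbb Z^I$ satisfy $\bar e_k(w,w)=0$ for all $k$. Let $U\subset\mathbb R^I$ be the span of the dimension vectors of the $w$-semistable modules.*

1. *The $w$-stable modules have bounded dimension.*
2. *There is a constant $K$ such that the dimension vector of every $M\in\overline{\mathcal T}_w$ is within distance $K\,w(M)$ of $U$.*

To apply it we need a good choice of potential. For rational $\theta$, let $\mathcal S(\theta)$ be the set of dimension vectors that occur for $\theta$-semistable modules for *every* nondegenerate potential.

For fixed $\theta$ and a fixed dimension vector, the existence of a semistable module is a closed condition on finitely many coefficients of the potential. This is because the moduli space of semistable nilpotent representations of $Q$ is projective [Ki]. Nondegeneracy holds outside countably many hypersurfaces [DWZ1]. We may therefore fix a very general potential, for which the semistable dimension vectors are exactly $\mathcal S(\theta)$ for every $\theta$.

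If $\theta_k\ne0$, mutation at $k$ identifies $\mathcal S(\theta)$ with the corresponding set for the mutated quiver and the weight (3.2); compare [Mou]. Indeed, suppose that $\theta_k>0$. A semistable module $M$ has $\operatorname{Hom}(S_k,M)=0$, so it lies in the tilt containing $S_k[-1]$. A subobject $M'$ in that tilt has $H^0M'\subset M$, and $H^1M'$ is a sum of copies of $S_k$. Hence $\theta(M')\le0$, and $M$ is still semistable. The case $\theta_k<0$ is dual, and gives the converse. Finally, use (M3) and the fact that mutation is an involution on nondegenerate potentials up to right equivalence.

**Proposition 4.5.** *We have $\eta_a(n)>0$ for $a\in S$ and $n\ge0$. For some $h$, the signs of $\eta$ have period $h$, and $C=C(h)$ satisfies $(C-1)^2=0$. All classes of sign $+$ have $m_\alpha=2$.*

*Proof.* **Step 1: signs.** Each $w^\alpha$ is a constant solution of (3.3). By (3.4), it gives a fixed point in $\mathbb Z^I$, which we denote by the same letter. Put $w=\sum_\alpha w^\alpha$. Its step values are positive on $S$, and its $J$-components vanish.

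We show by induction on the mutations that $\mathcal T\subset\overline{\mathcal T}_w$ in (M2), and that the pairings of $w$ with the c-vectors evolve by (3.2). Consider a mutation of type $a$ with c-vector $\mathbf c$, so that $w(\mathbf c)=w_a\ge0$.

If $\mathbf c$ is negative, (M2) gives $w(-\mathbf c)\ge0$. Hence $w_a=0$ and $a\in J$. If $\mathbf c$ is positive, every module in the new torsion class has $w\ge0$, so that class again lies in $\overline{\mathcal T}_w$. In both cases the pairings change by (3.2).

Thus $\eta>0$ on $S$. By Lemma 4.3, the signs of $\eta$ have period $h$. It follows that $C(n+h)=C\,C(n)$ and $C^Tw=w$. The c-vectors at vertices of $J$ are those of $Q_J$, so $Ce_i=e_i$ for $i\in J$.

**Step 2: $\bar e_k(w,w)=0$.** Let $\theta_a(n)$ be the weight of $x_a(n)$. For $c$ in a class $\alpha$, the c-vectors are positive, so the recursion for g-vectors reads

$$\theta_c(n)+\theta_c(n+p_c)=\sum_{a\in\alpha}\sum_pN^+_{ac;p}\,\theta_a(n+p),\qquad\theta_a(p)=-e_{(a,p)}\quad(0\le p<p_a).$$

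Hence $(A_+^\alpha)^\dagger\theta(z)=\iota(z)$, where each $\iota_c$ is a vector of Laurent polynomials. The $(a,p)$-component of $\sum_cw^\alpha_c\iota_c(1)$ is

$$-w_a^\alpha+\sum_{c,\ j>p}N^+_{ac;j}w_c^\alpha,$$

which equals $w^\alpha_{(a,p)}$ by (3.4). So $\sum_{a\in\alpha}\theta_a(z)$ has a pole of order $m_\alpha$ at $z=1$, and its leading coefficient is a positive multiple of $w^\alpha$.

Since $C(n)$ and its inverse grow subexponentially, the $\theta_a(n)$ are eventually quasi-polynomial. Let $l_\alpha\ge m_\alpha-1\ge1$ be their largest degree for $a\in\alpha$. Consider the finitely many limits of $\theta_a(n)/n^{l_\alpha}$ along residue classes, for all $\alpha$ and all $a\in\alpha$. By (3.6), $\bar e_k$ vanishes on every pair of these limits.

Taking $k=1$ shows that no two limits have opposite signs in any coordinate. So the sum of the limits belonging to $\alpha$ is non-zero. Up to a positive factor, this sum is the coefficient of $(1-z)^{-l_\alpha-1}$ in $\sum_{a\in\alpha}\theta_a(z)$. Therefore $l_\alpha=m_\alpha-1$, and the sum is a positive multiple of $w^\alpha$. Sublinearity now gives $\bar e_k(w,w)=0$.

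**Step 3: $C$ has finite order on $U$.** Let $M$ be a $w$-stable module, with dimension vector $\mathbf d$. If $M$ is supported in $J$, then $C\mathbf d=\mathbf d$.

Otherwise, choose a rational $\rho$ that is positive on $J$ and has $\rho(\mathbf d)=0$. For small rational $\epsilon>0$, the module $M$ is stable for $\theta=w+\epsilon\rho$. Both $\theta$ and $(C^T)^{-1}\theta$ are close to $w$ and positive on $J$. By Lemma 4.3, their first $h$ step values are non-zero and have the signs of $\eta$. Invariance under mutation gives

$$C^{\mp1}\mathbf d\in\mathcal S\big((C^T)^{\pm1}\theta\big).$$

For a fixed dimension vector, semistability at weights close enough to $w$ implies semistability at $w$. So $C^{\pm1}\mathbf d\in\mathcal S(w)$.

Thus $C$ is an automorphism of the semigroup $\mathcal S(w)\subset\mathbb N^I$. This semigroup is finitely generated, by part 1 of Proposition 4.4. Hence $C$ permutes its finitely many irreducible elements, and these span $U$.

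**Step 4: $C$ has finite order on $\mathbb R^I/U$.** The c-vector at a mutation of type $a\in S$ is the dimension vector of a module $M\in\overline{\mathcal T}_w$ with $w(M)=w_a$. By part 2 of Proposition 4.4, it is bounded modulo $U$. The c-vectors at vertices of $J$ lie in $U$.

Every c-vector is a bounded linear combination of boundedly many c-vectors at nearby mutations. So the powers of $C$ are bounded on the quotient by the rational subspace $U$, and $C$ has finite order there.

After replacing $h$ by a multiple, $C$ is the identity on $U$ and on $\mathbb R^I/U$. Hence $(C-1)^2=0$. The c-vectors and g-vectors are therefore $O(n)$, and Step 2 gives $m_\alpha=2$. ∎

### 4.3. Cubic and linear growth

The sequence $\eta^-$ is periodic and supported in $J$. With $\eta^0_a=1+z+\dots+z^{p_a-1}$, the series form of (3.3) is $A_+\eta^+=\eta^0+A_-\eta^-$. By (3.1),

$$\eta^+=A_+^{-1}\eta^0+A_-^\dagger(A_+^\dagger)^{-1}\eta^- .$$

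The last term has at most a simple pole at $z=1$, since it involves only the rows of $A_+^{-1}$ indexed by $J$. So $\eta^+$ is rational, with a pole of order exactly two in each component $a\in S$.

**Proof of case 3 of Theorem 1.1.** By symmetry, $\xi^+$ is periodic and $A_-^{-1}$ has a double pole at $z=1$. So

$$f=(A_-^\dagger)^{-1}(\eta^++\xi^+)$$

is rational, with a pole of order at most four. All terms are non-negative for $0<z<1$. For $a\in S_+\cap S_-$, which exists by Lemma 4.2, the order of the pole of $f_a$ is therefore exactly four. Thus $d_n\asymp n^3$. ∎

For the remaining case, and again in section 5, we use a consequence of row $a$ of (3.3):

(∗) *Suppose that $\zeta^-$ is bounded, and that $\zeta_a$ is bounded on a window of time for some $a$ in a class $\alpha$ of sign $+$. Then every $\zeta_c$ with $c\in\alpha$ is bounded on a window shorter by a fixed amount.*

Indeed, that row bounds $\zeta_c^+$ whenever $(N_+)_{ac}\ne0$, and the block $A_+^\alpha$ is irreducible.

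**Proof of case 2 of Theorem 1.1.** Suppose that $S_-=\emptyset$. By Lemmas 3.2 and 3.3, $\xi^-$ is bounded. Applied to $A_+^J$, the same lemmas show that $\xi_a^+$ is bounded for $a\in J$. We claim that $\xi$ is eventually positive on $S$.

Put $L_\alpha(n)=\sum_{a,p}v^\alpha_a\,\xi_{(a,p)}(n)$. By (3.2) and (4.1),

$$L_\alpha(n+1)-L_\alpha(n)=v^\alpha A_-(1)\,\xi^-(n)=\sum_\beta\kappa_{\alpha\beta}\sum_{c\in\beta}w_c^\beta\,\xi_c^-(n)$$

for some matrix $\kappa$. This matrix is invertible, because $A_-(1)$ is. Also $\kappa_{\alpha\beta}\le0$ for $\beta\neq\alpha$, because $v^\alpha$ vanishes on $\beta$.

So $L_\alpha$ can increase only at a time $n$ when $\xi_a(n)<0$ for some $a\in\alpha$. At such a time, Lemma 3.2 and (∗) bound all step values of types in $\alpha$ on any fixed window around $n$. Since $v^\alpha$ is supported in $\alpha\cup J$, formula (3.4) then bounds $L_\alpha(n)$. The increments of $L_\alpha$ are bounded, so $L_\alpha$ is bounded above.

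The vector $v=\sum_\alpha v^\alpha$ satisfies $v\le\delta$, with equality on $S$. Hence $vA_-(1)\ge\delta A_-(1)\ge0$ on $S$, while $vA_-(1)$ vanishes on $J$. So $\sum_\alpha L_\alpha$ is non-decreasing, and every $L_\alpha$ is bounded. As $\kappa$ is invertible, $\sum_n\xi_c^-(n)<\infty$ for $c\in S$. This proves the claim.

By Lemma 4.3, $\xi^-$ is now eventually periodic and eventually supported in $J$. So $f=(A_+^\dagger)^{-1}(\eta^-+\xi^-)$ is rational, with at most a double pole at $z=1$. Its coefficients are unbounded, since $\eta$ is. Thus $d_n\asymp n$. ∎

## 5. Equations of q-Painlevé type

In this section both $S_+$ and $S_-$ are non-empty.

For $s\in\mathbb R^I$, let $s_a(n)$ be the maximum of $\langle m,s\rangle$ over the exponents $m$ of the Laurent polynomial $x_a(n)$. These numbers solve the max-plus version of the T-system, whose time step we denote by $\psi$. The vectors $\zeta(n)=B\psi^n(s)$ form a tropical solution. Up to Laurent polynomials in $z$, we have

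$$A_+^\dagger s(z)=\zeta^-(z),\qquad A_-^\dagger s(z)=\zeta^+(z). \tag{5.1}$$

### 5.1. The Casimirs

**Proof of Theorem 1.2(a).** If $B\gamma=0$, the F-polynomials cancel in $(\varphi^n)^*y^\gamma$, leaving $y^{C(n)\gamma}$. So Proposition 4.5 gives $Z_{n+2h}Z_n=Z_{n+h}^2$.

By Lemma 4.2, $\Xi$ has a pole of order four at $z=1$. Put $\delta(z)=(1-z)^4(1,\dots,1)\,\Xi(z)$. Then $\delta(1)=\delta>0$ and $\delta(z)A_\pm(z)=O((1-z)^2)$.

It follows that the sequences $\delta_a$ and $n\delta_a+\delta_a'(1)$ solve both linear recurrences $A_\pm^\dagger s=0$. They are therefore max-plus solutions with $\zeta=0$. After clearing denominators, they give integer vectors $\delta,\tau\in\ker B$ with $\psi^n(\delta)=\delta$ and $\psi^n(\tau)=\tau+n\delta$.

For $\gamma\in\ker B$, the mutation rule gives $\varphi^*y^{\psi(\gamma)}=y^\gamma$. Take $q=y^\delta$ and $t=y^{-\tau}$. ∎

### 5.2. A tropical first integral

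**Proposition 5.1.** *Every tropical solution starting in $\operatorname{im}B$ is bounded. In particular, the integer ones are periodic.*

*Proof.* Put $H_z(s)=\sum_as_a(z)$ for $0<z<1$. This is a sublinear function of $s$.

**Step 1: $(1-z)^2H_z(s)\to\infty$ as $z\to1$, for some integer $s$.** The g-vector is an exponent of $x_a(n)$, so $s_a(n)\ge-Kn|s|$.

Choose $a\in S_+\cap S_-$, and an integer $s$ such that $\zeta=Bs$ has $\zeta_a(0)\ne0$. Suppose that eventually $\zeta\ge0$ on $S_+$ and $\zeta\le0$ on $S_-$. Then $\zeta^-$ is bounded, by Lemma 4.3, and $\zeta$ eventually vanishes on $S_+\cap S_-$. By Lemma 4.2 and (∗), $\zeta$ is bounded, hence periodic. This contradicts $\zeta_a(0)\ne0$.

So $\sum_n\zeta_c^-(n)=\infty$ for some $c\in S_+$, or $\sum_n\zeta_c^+(n)=\infty$ for some $c\in S_-$. The assertion now follows from (5.1).

**Step 2: the limit function.** Divide $H_z$ by its maximum on the unit sphere. Along a sequence $z\to1$, the quotients converge to a non-zero sublinear function $H$. By Step 1, contributions of size $O((1-z)^{-2})$ disappear in the limit. Hence $H\ge0$.

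For $\gamma\in\ker B$, all exponents of $x_a(n)$ have the same pairing with $\gamma$, and this pairing is $O(n)$. So $H$ is invariant under translation by $\ker B$. Finally, the identity $H_z(s)=\sum_as_a(0)+zH_z(\psi s)$ gives $H\circ\psi=H$.

It remains to show that $H$ vanishes only on $\ker B$. For then $H$ is a proper invariant function on $\mathbb R^I/\ker B\cong\operatorname{im}B$.

**Step 3: the cone $\{H=0\}/\ker B$ contains no line.** Suppose that a cluster variable has $x_i^d$ in its denominator. It is also Laurent in the adjacent cluster, so its coefficient of $x_i^{-d}$ is divisible by the $d$th power of the exchange binomial at $i$. Its Newton polytope therefore contains a translate of the segment $[0,dBe_i]$. Summing over the variables and passing to the limit gives

$$H(s)+H(-s)\ge|(Bs)_i|\,H(-e_i). \tag{5.2}$$

The map $\psi$ sends $e_{(a,0)}$ to $-e_{(a,p_a-1)}$, and it sends $-e_{(a,p)}$ to $-e_{(a,p-1)}$ for $p\ge1$. So $H$ takes a single value $h_a$ on all these vectors.

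If the cone contains a line, (5.2) shows that some $h_c$ vanishes. Whenever $h_c=0$, inequality (5.2) with $s=e_{(c,0)}$ gives $h_a=0$ for all $a$ with $(N_\pm)_{ac}\ne0$. By Lemma 3.1, every $h_a$ vanishes. So $H$ vanishes on the negative orthant. As $\ker B$ contains the positive vector $\delta$, we get $H=0$, a contradiction.

**Step 4: the cone is zero.** Otherwise, Brouwer's theorem gives an invariant ray in it. That is, there is $s$ such that $\zeta=Bs$ has step values $\rho^nu$, with $\rho>0$ and $u\ne0$. By symmetry, suppose that $u^+\ne0$.

On the support of $u^+$, equation (3.3) gives $A_+(1/\rho)u^+\le0$. So the corresponding principal submatrix is not an M-matrix. Hence $\rho=1$, and the support contains a class $\alpha$ of sign $+$.

Choose $a\in\alpha\cap S_-$. Since $u^-$ vanishes on $\alpha$, the first equation in (5.1) gives $s_a(z)=O((1-z)^{-2})$. Since $u_a^+>0$, the second gives $s_a(z)\gtrsim(1-z)^{-3}$. This is a contradiction. ∎

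### 5.3. Degrees and spaces of initial conditions

**Proof of Theorem 1.2(b).** For integer $s$, the sequence $\zeta$ is periodic. By (5.1), $s(z)$ is then rational, with a pole of order at most three at $z=1$. Since $s_a(n)\ge-Kn|s|$, the $s_a(n)$ are eventually quasi-polynomials of degree at most two. Degree two occurs, by Step 1 above.

So the Newton polytopes of the $x_a(n)$ have diameter $O(n^2)$, and this order is attained along an arithmetic progression. This proves the claim for the T-system.

On the generic leaf, $F_a(n)$ has Newton polytope equal to the projection of the original one along $\ker B$. The map $B$ identifies this projection with a translate of the Newton polytope of $x_a(n)$. By Gauss's lemma, distinct F-polynomials remain coprime on the generic leaf. Now $1+Y_a(n)$ has numerator $F_a(n)F_a(n+p_a)$, and its denominator is a product of other F-polynomials and a monomial of degree $O(n)$. This proves the claim on the leaf. ∎

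**Proof of Theorem 1.2(c).** The generic leaf is a torus $T$ with cocharacter lattice $\mathbb Z^I\cap\operatorname{im}B$. Its invariant volume form $\Omega$ is preserved by $\varphi$ up to a constant. The map $\varphi$ permutes the toric divisorial valuations according to (3.2).

The coordinate hyperplanes cut out a complete projective fan in $\operatorname{im}B$. By Proposition 5.1, its rays lie in a finite invariant set $\mathcal R$ of rational rays. By star subdivisions, refine it to a simplicial projective fan whose set of rays is $\mathcal R$. Let $X_0$ be the toric variety and $D_0$ its boundary.

Let $\mathcal E$ be the finite set of prime divisors of the adjacent cluster tori that are not divisors on $T$. The union of $T$ and the adjacent tori changes only in codimension two under mutation [GHK, section 3]. So $\varphi$ permutes the set of valuations consisting of the prime divisors of $T$ together with $\mathcal E$.

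Along each $E\in\mathcal E$, the form $\Omega$ has order zero and some $1+y_i$ vanishes. Let $G_i\subset X_0$ be the closure of $\{y_i=-1\}$. By the choice of fan, it contains no torus orbit. Hence, for $0<\epsilon'\ll\epsilon\ll1$, the pair

$$\Big(X_0,\ (1-\epsilon')D_0+\epsilon\sum_iG_i\Big)$$

is Kawamata log terminal, and every $E\in\mathcal E$ has log discrepancy less than one. By [BCHM, Corollary 1.4.3], there is a projective birational morphism $X\to X_0$, with $X$ normal, whose exceptional divisors are exactly those in $\mathcal E$.

The prime divisors of $X$ are those of $T$, those in $\mathcal E$, and those given by $\mathcal R$. Since $\varphi$ permutes them, it is an isomorphism in codimension one. It preserves the reduced divisor $D=-\operatorname{div}\Omega$, whose components are given by $\mathcal R$. ∎

## 6. Examples

### 6.1. Period 1 quivers

For a palindromic tuple $(a_1,\dots,a_{N-1})$ we have $A_\pm=1+z^N-\sum_ja_j^\pm z^j$. Put $k_\pm=\sum_ja_j^\pm$.

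If $k_\pm\le1$, then $A_\pm$ has no positive zero. If $k_\pm=2$, then $A_\pm=(1-z^p)(1-z^{N-p})$ for some $p$. If $k_\pm\ge3$, then $A_\pm$ has a zero in $(0,1)$.

So the entropy vanishes exactly when $k_+,k_-\le2$. This is the analogue for Y-systems of the classification conjectured in [FH]. Case 3 consists precisely of the Y-systems of Somos type. These therefore all have quadratic growth on leaves and a space of initial conditions, including the higher-order families of [HI].

### 6.2. Bipartite quivers

For a bipartite recurrent quiver, $A_\pm=1+z^2-z\Gamma_\pm$, where $\Gamma_\pm$ are commuting adjacency matrices. Thus $\lambda=1$ if and only if both spectral radii are at most two. In particular, a weakly subadditive labelling implies zero entropy, as conjectured in [GP].

### 6.3. A non-commuting example

Consider the following T-system, modelled on those of non-simply laced quantum affinizations (see [M1]):

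$$\begin{aligned}
X_{u-2}X_{u+2}&=V_u+X_u^2, &V_{u-1}V_{u+1}&=X_{u-1}X_{u+1}X'_{u-1}X'_{u+1}+W_u^2,\\
X'_{u-2}X'_{u+2}&=V_u+X_u'^2, &W_{u-1}W_{u+1}&=X_u^2X_u'^2+V_u^2 .
\end{aligned}$$

Put $\mu=z+z^{-1}$. After dividing row $a$ by $z^{p_a/2}$, its matrices are

$$A_+=\begin{pmatrix}\mu^2-2&0&-\mu&-2\\0&\mu^2-2&-\mu&-2\\-1&-1&\mu&0\\0&0&0&\mu\end{pmatrix},\qquad
A_-=\begin{pmatrix}\mu^2-4&0&0&0\\0&\mu^2-4&0&0\\0&0&\mu&-2\\0&0&-2&\mu\end{pmatrix}.$$

They do not commute. They satisfy (3.1), so they come from a quiver [M1]. The determinants are $\mu^2(\mu^2-2)(\mu^2-4)$ and $(\mu^2-4)^3$, so Theorem 1.2 applies. Here $J_+$ is non-empty: it consists of the type $W$.

## 7. Conclusions

For regular periods of quivers, the entropy and the type of a Y-system are decided by the positive zeros of two determinants. Beyond periodicity and linear growth, the only behaviour with zero entropy is of q-Painlevé type, and it always comes with a space of initial conditions.

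Our proofs do not cover periods that are not regular, for which $A_\pm(z)$ need not have non-positive off-diagonal entries. Nor do they cover exchange matrices that are only skew-symmetrizable. We have also not constructed Lax pairs, or first integrals at $q=1$. The convex function $H$ of section 5.2 is a natural candidate for the tropicalization of such an integral.

## Appendix: Proof of Proposition 4.4

We use the following results for each finite-dimensional algebra $\Lambda_k$.

**(G1)** [DF] A generic presentation of weight $\theta+\theta'$ splits into presentations of weights $\theta$ and $\theta'$ if and only if $e_k(\theta,\theta')=e_k(\theta',\theta)=0$. The weights of the indecomposable summands of a generic presentation form the *canonical decomposition*. It is characterized by the generic indecomposability of its terms and the vanishing of $e_k$ between them.

**(G2)** [AI, Fei] A module $M$ lies in $\overline{\mathcal T}_\theta$ if and only if $\operatorname{Hom}(\sigma,M)$ is surjective for some presentation $\sigma$ of weight $L\theta$, with $L\ge1$.

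Recall also that $\operatorname{Hom}(\sigma,\sigma'[1])$ is the cokernel of $\operatorname{Hom}(\sigma,\operatorname{coker}\sigma')$.

**We first show that $e_k(w,w)=0$.** The number $e_k(Lw,L'w)$ is the corank of the map $(a,b)\mapsto\sigma'a+b\sigma$, for generic $\sigma$ and $\sigma'$. For fixed $\sigma'$, this is a linear matrix evaluated at generic $L\times L$ matrices. By Amitsur's theorem on generic division algebras, its corank is divisible by $L$ (see [DM]). Likewise it is divisible by $L'$.

Since $\bar e_k(w,w)=0$, it follows that $e_k(Lw,L'w)=0$ for all large coprime $L,L'$. Apply this to four large pairwise coprime integers, and use subadditivity. We obtain $e_k(Lw,Lw)=0$ for all large $L$.

By (G1), the canonical decomposition of $L(L+1)w$ consists of $L+1$ copies of that of $Lw$, and also of $L$ copies of that of $(L+1)w$. So all multiplicities in the decomposition of $Lw$ are divisible by $L$. Thus $w$ is a sum of terms of that decomposition. As $e_k$ vanishes on every pair of such terms, equal or not, $e_k(w,w)=0$.

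**Part 1.** Let $P_0,P_1$ be the projectives over $\Lambda_k$ given by $w^+,w^-$, and let $V_k=\operatorname{Hom}(P_1,P_0)$. We view maps between projectives as matrices with entries in $\Lambda_k$. For generic $\sigma,\sigma'\in V_k$, every $\chi\in V_k$ can be written as

$$\chi=\sigma'a+b\sigma,\qquad a\in\operatorname{End}P_1,\quad b\in\operatorname{End}P_0. \tag{A.1}$$

Those $\chi$ for which $a$ and $b$ can be chosen with entries in $\mathfrak m$ form a subspace of codimension at most $\sum_iw_i^2$. The generic codimension is non-decreasing in $k$, so it is constant for $k\ge l$, for some $l$. Consequently, for $k\ge l$ and generic $\sigma,\sigma'$, the matrices $a$ and $b$ can be chosen with entries in $\mathfrak m$ whenever $\chi$ has entries in $\mathfrak m^l$.

Let $M$ be a $w$-stable right module over $\Lambda_k$, with $k\ge l$. Put $M_j=\operatorname{Hom}(P_j,M)$. By (G1) and (G2), a generic $\sigma\in V_k$ acts as an isomorphism $M_0\to M_1$. Writing all operators on the right, (A.1) becomes a partial fraction identity:

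$$\sigma'^{-1}\chi\,\sigma^{-1}=a\,\sigma^{-1}+\sigma'^{-1}b. \tag{A.2}$$

Fix a generic affine line in $V_k$. Let $R\subset\operatorname{End}_{\mathbb C}M$ be spanned by the image of $\Lambda_k$ and the operators $\mu(\sigma^{-1})_{ij}\mu'$. Here $\mu,\mu'\in\Lambda_k$, and $\sigma$ runs over the points of the line that are invertible on $M$. Apply (A.2) to matrices $\chi$ with a single non-zero entry. By continuity in $\sigma$ and $\sigma'$, this shows that $R$ is an algebra.

An $R$-submodule $M'$ satisfies $M_1'\sigma^{-1}\subset M_0'$, so $w(M')\ge0$. By stability, $M'=0$ or $M'=M$. Burnside's theorem gives $R=\operatorname{End}_{\mathbb C}M$.

We claim that $M\mathfrak m^l=0$. Otherwise $R\mathfrak m^lR=R$. Choose $u\ne0$ in $M$ with $u\mathfrak m=0$, and apply (A.2) to matrices $\chi$ with entries in $\mathfrak m^l$. Then $a$ and $b$ have entries in $\mathfrak m$. The terms containing $a$ annihilate $u\Lambda_k$, and the terms containing $b$ have image in $M\mathfrak m$. Hence

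$$M=uR=uR\mathfrak m^lR\subset M\mathfrak m,$$

which is impossible.

By the Cayley–Hamilton theorem, the operators $\sigma^{-1}$ along our line span a space of dimension at most $\dim M_1$. With $|w|=\sum_i|w_i|$, this gives

$$(\dim M)^2=\dim R\le\dim\Lambda_l+(\dim\Lambda_l)^2\,|w|^3\dim M .$$

So $\dim M$ is bounded independently of $M$.

**Part 2.** This argument is related to the description of TF equivalence classes for E-tame algebras in [AI].

There are only finitely many possibilities for the canonical decomposition $w=\theta_1+\dots+\theta_m$. Choose one that occurs over $\Lambda_k$ for infinitely many $k$. A generic presentation of weight $Lw$ then splits into presentations of weights $\theta_j$. So by (G2), each $\theta_j$ is non-negative on $\overline{\mathcal T}_w$. Hence $0\le\theta_j(M)\le w(M)$ for $M\in\overline{\mathcal T}_w$. It suffices to show that every integer vector $\rho\in U^\perp$ lies in the span of the $\theta_j$.

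Work over one such $\Lambda_k$. Let $G$ be the cokernel of a generic presentation of weight $w$. It belongs to $\overline{\mathcal T}_w$, because $e_k(w,w)=0$.

Let $M\in\overline{\mathcal T}_w$. If $w(M)=0$, then $\rho(M)=0$. If $w(M)>0$, there is a non-zero map $G\to M$. Its image $M'$ has bounded dimension and lies in $\overline{\mathcal T}_w$. So either $w(M')\ge1$, or $w(M')=\rho(M')=0$. Induction on the dimension, applied to $M/M'$, gives

$$|\rho(M)|\le K\,w(M)$$

for some integer $K$.

Put $\theta_\pm=Kw\pm\rho$. Then $\overline{\mathcal T}_w\subset\overline{\mathcal T}_{\theta_\pm}$. Applying (G2) to $G$ gives $e_k(L\theta_\pm,w)=0$ for some $L$. The same argument for the opposite algebra and the weight $-w$ gives $e_k(w,L\theta_\pm)=0$, after enlarging $K$ and $L$.

So some presentation of weight $L\theta_\pm$ has its cokernel in $\overline{\mathcal T}_w\subset\overline{\mathcal T}_{\theta_\mp}$. By (G2) again, after replacing $L$ by a multiple,

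$$e_k(L\theta_+,L\theta_-)=e_k(L\theta_-,L\theta_+)=0 .$$

By (G1), a generic presentation of weight $2KLw$ has a summand of weight $L\theta_+$. All its indecomposable summands have weights among the $\theta_j$. By the Krull–Schmidt theorem, $\theta_+$ lies in the span of the $\theta_j$, and hence so does $\rho$. ∎
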